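\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\vol}{\operatorname{vol}}

\title{The Lorentz gas with an infinite-range potential:\\
the linear Boltzmann equation for every Delone set with a density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Boltzmann--Grad limit of the Lorentz gas for deterministic configurations of scatterers. For scatterers of finite range the limit is known to depend on the configuration, and the linear Boltzmann equation fails in crystals. We show that this dependence disappears for repulsive potentials of infinite range that decay like $e^{-r^a}$, with $a>(d-1)/2$ in dimension $d\ge2$. For every Delone set with an asymptotic density, and on every finite time interval, the trajectory converges in law to the Markov process of the linear Boltzmann equation without angular cutoff. No randomness, periodicity or equidistribution is required of the configuration. The result covers Gaussian potentials in dimensions two to four and the Yukawa potential in dimension two.
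\end{abstract}

\section{Introduction}

We consider a classical particle moving among fixed scatterers,
\begin{equation}\label{newton}
\ddot x=-\nabla_x\sum_{q\in Q}u\Big(\frac{|x-q|}{\eps}\Big),\qquad Q=\eps^{\frac{d-1}{d}}\cP\subset\R^d,\qquad |\dot x(0)|=1,
\end{equation}
in the Boltzmann--Grad limit $\eps\to0$. Here $d\ge2$, $u$ is a repulsive potential, $\cP$ is a given point set of density one, and only the initial condition is random. According to Lorentz \cite{Lo}, the phase space density of the particle should solve in the limit the linear Boltzmann equation
\begin{equation}\label{boltz}
\left\{\begin{array}{l}
\partial_tf+v\cdot\nabla_xf=\cL f,\qquad (x,v)\in\R^d\times\Sp,\\[1mm]
\displaystyle\cL f(v)=\int_{v^\perp}\big(f(v')-f(v)\big)\,dw,\qquad v'=\cos\theta(|w|)\,v+\sin\theta(|w|)\frac{w}{|w|},
\end{array}\right.
\end{equation}
where $\theta(r)$ is the deflection angle at impact parameter $r$.

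For scatterers of finite range, the validity of \eqref{boltz} depends on $\cP$. It holds for Poisson and related random configurations \cite{Ga,Sp,BBS}, and for randomly thinned or displaced lattices \cite{CPR,We}. Golse \cite{Go} proved that it fails for periodic configurations, where the limit is a process with memory \cite{CG,MS1}. The most general result for deterministic sets is due to Marklof and Str\"ombergsson \cite{MS2}. They assume that $\cP$, randomly rotated and stretched, converges to a point process, and they express the limiting dynamics through this process. The compact support of the potential is essential in their work. The extension to crystals with rapidly decaying potentials of infinite range is posed as a problem in \cite{Ma}.

The results we know for infinite range all concern random media. Desvillettes and Pulvirenti \cite{DP} treat power laws, truncated at an $\eps$-dependent distance, in a Poisson configuration; see \cite{NSV} for the limits expected without truncation. Ayi \cite{Ay} and Egginton and Theil \cite{ET} treat a tagged particle in a random gas with untruncated potentials, which in \cite{ET} decay like $e^{-r^a}$ with $a>3$/$2$ and $d=3$.

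We solve the problem for repulsive potentials that decay like $e^{-r^a}$ with $a>(d-1)/2$. The answer is that the limit is \eqref{boltz} for \emph{every} Delone set of density one. This includes lattices, quasicrystals, and sets for which no limit is known in the case of hard spheres.

The mechanism is as follows. A scatterer at impact parameter less than $R=|\log\eps|^{1/a}$ typically turns the particle by much more than $\eps$, and thereby changes the list of scatterers met afterwards. There are about $R^{d-1}$ such collisions per unit time. Almost all of them are too grazing to be seen in \eqref{boltz}, but they have a regularizing effect. If a function of the future path is averaged over a small range of impact parameters, it becomes insensitive to small changes of the velocity. We transfer this regularity to the position by tilting a line about one scatterer, which shifts it at the next one. It follows that the future of a particle leaving a strong collision has the same statistics as that of any other particle with this macroscopic position and velocity. This is Boltzmann's hypothesis of molecular chaos. The argument uses only first and second moments of the number of scatterers in a tube, and these can be estimated for any Delone set.

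Several tools are borrowed. The shadowing argument is a form of the anti-integrable limit \cite{AA}, which has been applied to small scatterers before, see the survey \cite{BT}. Its use to compare averages is modeled on the absolute continuity of stable foliations \cite{AS}. We remove the far tail of the potential by a Gronwall estimate as in \cite{Ay,ET}, and the oscillations of the density by velocity averaging \cite{DL} as in \cite{DG}.

Section \ref{prelim} contains the notation and hypotheses. Section \ref{res} states the convergence result, Theorem \ref{th1}, and the molecular chaos property, Theorem \ref{th2}. We deduce the former from the latter in Section \ref{proof1}, and prove the latter in Section \ref{proof2}.

\section{Preliminaries}\label{prelim}

\paragraph{Notation.} With $a$ the exponent in \eqref{hypu} below, we set
\[
L=\log\frac1\eps,\quad \ell=\eps^{\frac{d-1}d},\quad R=L^{\frac1a},\quad R_*=L^{\frac3a+\frac{2(d+1)}{a^2}},\quad M_j=\exp\big((\log L)^{j+1}\big).
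\]
For small $\eps$, each term of the list $L,M_1,M_2,M_3,e^{L^{1/4}},1/\eps$ exceeds any fixed power of the previous one. For an interval $I\subset[0,\infty)$, $\vol I$ is the volume of $\{w\in\R^{d-1}:|w|\in I\}$, and $N=\vol[0,R]$. We write $z=(x,v)$ and $dz=dx\,dv$. In all estimates, measures are restricted to an arbitrary fixed bounded region of space. The constants $c,C>0$ may depend on this region, but not on $\eps$.

\paragraph{The configuration.} We assume that $\cP$ is a Delone set: its points are at mutual distance at least $c$, and every ball of radius $C$ contains one of them. We also assume that it has density one, in the sense that $m_\eps=\eps^{d-1}\sum_{q\in Q}\delta_q$ converges vaguely to the Lebesgue measure. Let $\phi\in C_c^\infty(\R^d)$ be an even probability density, positive on a sufficiently large ball, and let $\phi_\ell=\ell^{-d}\phi(\cdot/\ell)$. Then $\rho_0=\phi_\ell*m_\eps$ and $\rho=\phi_\ell*\rho_0$ satisfy
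\begin{equation}\label{rho}
c\le\rho_0,\rho\le C,\qquad|\nabla\rho|\le C/\ell,\qquad\rho_0\rightharpoonup1\quad\text{weak-$\star$ in }L^\infty.
\end{equation}

\paragraph{The potential.} We assume that $u\in C^\infty(0,\infty)$, $u'<0$, $u(0+)>1/2$, and
\begin{equation}\label{hypu}
u(y)=Ay^{-\gamma}e^{-y^a}\quad\text{for large }y,\qquad A>0,\quad\gamma\in\R,\quad a>\frac{d-1}2.
\end{equation}
The substitution $s=y\sqrt{1-2u(y)}$ in the classical formula for the deflection angle gives
\begin{equation}\label{theta}
\theta(r)=2\int_0^\infty\frac{k(r\cosh t)}{\cosh t}\,dt\in(0,\pi),\qquad k(s)=\frac{-yu'(y)}{1-2u(y)-yu'(y)}.
\end{equation}
Our last assumption is the usual one that $\theta'<0$. It holds if $-yu'/(1-2u)$ has negative derivative on $\{u<1/2\}$. This is the case for $u=Ae^{-y^a}$ with $A>1/2$, and for $u=Ae^{-y}/y$.

\paragraph{The truncated dynamics.} Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. As an intermediate object we use \eqref{newton} with $u_\eps=u\chi(\cdot/R_*)$ in place of $u$, at energy $1/2$. Let $V$ be the total potential and $\kappa=(1-2V)_+^{1/2}$ the speed. We write $\dot x=\kappa v$ and denote the flow of $z=(x,v)$ by $Z_t$. Its generator and invariant measure on $\{\kappa>0\}$ are
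\[
\cX=\kappa v\cdot\nabla_x+P_v\nabla\kappa\cdot\nabla_v,\qquad d\mu=\kappa^{d-2}dz,
\]
where $P_v$ is the projection onto $v^\perp$. A \emph{collision} is a passage through one of the balls $B(q,\eps R_*)$. These balls are disjoint and occupy a vanishing fraction of space, and
\begin{equation}\label{force}
\int_{B(q,\eps R_*)}|\nabla\kappa|\,dx\le C\eps^{d-1}.
\end{equation}
During a collision, $\frac{d^2}{dt^2}|x-q|^2=2(1-2u_\eps-yu_\eps')\ge c$, where $y=|x-q|/\eps$. A passage through $B(q,\eps r)$, $r\le R_*$, therefore lasts at most $C\eps r$.

A \emph{state} is a triple $\zeta=(q,v,w)$ with $q\in Q$, $v\in\Sp$ and $w\perp v$. It describes the oriented line $q+\eps w+\R v$. We set
\[
z^\pm(\zeta)=(q+\eps w\pm\eps R_*v,\,v),\qquad d\nu=dm_\eps(q)\,dv\,dw.
\]
Let $\Theta$ be the deflection angle of $u_\eps$. A collision with incoming state $\zeta$ has the outgoing state
\begin{equation}\label{S}
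S\zeta=\Big(q,\ \cos\Theta\,v+\sin\Theta\frac w{|w|},\ \cos\Theta\,w-|w|\sin\Theta\,v\Big),\qquad\Theta=\Theta(|w|).
\end{equation}
The measure $\nu$ is the flux of $\mu$ into the balls. Hence $S$ preserves $\nu$, and the number of collisions that begin during $[0,t]$ with a state in a set $B$ has $\mu$-integral $t\nu(B)$.

\begin{lemma}\label{angle}
There is $r_\eps\to0$, $r_\eps\ge2/L$, such that for small $\eps$:
\begin{itemize}
\item[(i)] $|\Theta'|+|\Theta''|\le L^C(\Theta+\eps^2)$ on $[r_\eps/2,\infty)$;
\item[(ii)] $\min(-\Theta',\sin\Theta)\ge L^{-C}\Theta$ on $[r_\eps,2R]$, and $\Theta''\ge L^{-C}\Theta$ on $[R/2,2R]$;
\item[(iii)] $L^{-C}\le e^{r^a}\Theta(r)\le L^C$ on $(0,2R]$, and $\Theta\le\eps^{1+c}$ on $[2R,\infty)$.
\end{itemize}
Moreover, $\Theta\to\theta$ in $L^1(r^{d-2}dr)$.
\end{lemma}

\begin{proof}
As $s\to\infty$ we have $k^{(j)}(s)\sim(-as^{a-1})^j\,as^au(s)$. Laplace's method in \eqref{theta} gives
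\[
\theta^{(j)}(r)\sim(-ar^{a-1})^j\sqrt{2\pi a}\;r^{a/2}u(r),\qquad r\to\infty.
\]
The truncation changes $k$ only for $s\ge R_*/3$, where both versions of $k$ and their derivatives are $O(e^{-s^a/2})$. So $\Theta-\theta$ is $O(e^{-L^2})$ uniformly, and also in $C^2([1/L,\infty))$. Since $0<\theta<\pi$ and $\theta'<0$, it remains to let $r_\eps$ tend to zero slowly enough.
\end{proof}

\section{Main results}\label{res}

\paragraph{The limiting process.} The total cross section in \eqref{boltz} is infinite. We represent the solution by a jump process on the sphere, as is done in \cite{GPR} for kernels with an algebraic singularity. Fix $e\in\Sp$. Let $(t_i,w_i)$ be a Poisson process on $(0,\infty)\times e^\perp$ with intensity $dt\,dw$, and let $O(w)$ be the rotation by $\theta(|w|)$ in the plane $(e,w)$. Since $\int\theta(|w|)dw<\infty$, the product $O_t$ of the $O(w_i)$ with $t_i\le t$, ordered from left to right by increasing time, converges almost surely. If $\mathbf v(0)=Oe$ with $O\in SO(d)$, we set $\mathbf v(t)=OO_te$ and $\mathbf x(t)=\mathbf x(0)+\int_0^t\mathbf v$. This is a Markov process with generator $v\cdot\nabla_x+\cL$. As $\cL$ is symmetric, an initial density $f^0$ evolves into
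\begin{equation}\label{rep}
f(t,x,Oe)=\mathbb E\,f^0\Big(x-\int_0^tOO_se\,ds,\ OO_te\Big).
\end{equation}
For $f^0\in C_c^\infty$, this is a classical solution of \eqref{boltz}, smooth and compactly supported in $(x,v)$.

\begin{theorem}[Boltzmann--Grad limit]\label{th1}
Let $\cP$ and $u$ be as in Section \ref{prelim}, and let $(x(0),\dot x(0))$ and $(\mathbf x(0),\mathbf v(0))$ have the same density $f^0$ on $\R^d\times\Sp$. Let $t_0>0$. As $\eps\to0$, the solution of \eqref{newton} exists on $[0,t_0]$ with probability tending to one, and $x$ converges in law to $\mathbf x$ in $C([0,t_0],\R^d)$. The finite-dimensional distributions of $(x,\dot x)$ converge to those of $(\mathbf x,\mathbf v)$. In particular, the law of $(x(t),\dot x(t))$ converges weakly to the solution \eqref{rep} of \eqref{boltz}.
\end{theorem}

The potential in this statement is not truncated. The restriction $a>(d-1)/2$ is used only once, in Lemma \ref{goodlem}, to rule out two successive deflections of order $\eps$. It excludes the three-dimensional Yukawa potential, which is the endpoint case. We do not treat power laws either, and the proof gives no rate of convergence.

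\paragraph{Molecular chaos.} Let $H$ be a Lipschitz function on $C([0,t_0],\R^d)$, independent of $\eps$, such that $|H|\le1$ and $H=0$ on paths that start outside some ball. We call \emph{observable} the function $F(z)=H(x(\cdot))$, where $x(\cdot)$ is the truncated trajectory issued from $z$. We set $F=0$ where $\kappa=0$. Since the speed is at most one,
\begin{equation}\label{lip}
|F\circ Z_t-F|\le C|t|.
\end{equation}

\begin{theorem}[Molecular chaos]\label{th2}
Let $F$ be an observable, let $\Psi(x,v,w)$ be continuous with compact support, and let $\psi(x,v)=\int_{v^\perp}\Psi\,dw$. Then
\[
\lim_{\eps\to0}\Big(\int\Psi\,(F\circ z^+)\,d\nu-\int\psi F\,dz\Big)=0.
\]
\end{theorem}

The statement pairs functions of the future with outgoing states. This is where the direction of time enters.

\section{Proof of Theorem \ref{th1}}\label{proof1}

We assume Theorem \ref{th2} in this section. By approximation in $L^1$, we may suppose that $f^0\in C_c^\infty$.

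\paragraph{Step 1: reduction to the truncated dynamics.} Let $R_1=L^{2/a}$, and call a passage through a ball $B(q,2\eps R_1)$ a visit. The flux of visits is $O(R_1^{d-1})$. Hence, with probability tending to one, the truncated trajectory $\tilde x$ starts outside the balls $B(q,\eps R_*)$ and makes at most $R_1^d$ visits before $t_0$.

Let $D=|x-\tilde x|/\eps+|\dot x-\dot{\tilde x}|$. The two force fields differ by at most $\eps^{-C}e^{-cR_*^a}$. As long as $D\le c$, the Hessian of $V$ on the segment $[x,\tilde x]$ is bounded by $C\eps^{-2}$ during a visit and by $1$ otherwise. The Gronwall factor for $D$ is thus $e^{CR_1}$ for each visit, and $C/\eps$ for each interval between visits. This gives
\[
\sup_{[0,t_0]}D\le\exp\big(C(R_1+L)R_1^d-cR_*^a\big)\longrightarrow0.
\]
It is therefore enough to treat the truncated flow with the initial measure $f^0d\mu$.

\paragraph{Step 2: convergence of the generator.} We claim that for $\psi\in C_c^\infty(\R^d\times\Sp)$ and any observable $F$,
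\begin{equation}\label{gen}
\int F\,\cX\psi\,d\mu=\int F\,(v\cdot\nabla_x\psi-\cL\psi)\,dz+o(1).
\end{equation}
The first term of $\cX$ gives the transport term. The second one is $\dot v\cdot\nabla_v\psi$, and we integrate it collision by collision. During a collision $v$ turns monotonically by the angle $\Theta$, while $x$ and $F$ change by $O(\eps R_*)$. In terms of outgoing states, and by Lemma \ref{angle}, the contribution is $\int\Psi\,(F\circ z^+)\,d\nu+o(1)$ with
\[
\Psi(x,v,w)=\psi(x,v)-\psi\big(x,\cos\theta(|w|)\,v-\sin\theta(|w|)\,w/|w|\big).
\]
Since $|\Psi|\le C\theta(|w|)$, we can cut off $\Psi$ near $w=0$ and $w=\infty$ with an error that is small uniformly in $\eps$. Since $\int\Psi\,dw=-\cL\psi$, Theorem \ref{th2} yields \eqref{gen}.

\paragraph{Step 3: conclusion.} Let $\psi_t$ be the solution \eqref{rep} with initial value $\psi_0\in C_c^\infty$. Each $F\circ Z_s$, $s\ge0$, is an observable with a larger $t_0$. The invariance of $\mu$ gives
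\[
\int\psi_tF\,d\mu-\int\psi_0\,(F\circ Z_t)\,d\mu=\int_0^t\!\!\int(\partial_s\psi_s+\cX\psi_s)\,(F\circ Z_{t-s})\,d\mu\,ds.
\]
The inner integral is bounded by \eqref{force} and tends to zero by \eqref{gen}, so the left side tends to zero. Let $t_1<\dots<t_k$ and $\varphi_i\in C_c^\infty(\R^d)$. We obtain
\[
\int\psi_0\prod_{i\ge1}\varphi_i(x(t_i))\,d\mu=\int\psi_{t_1}\varphi_1\prod_{i\ge2}\varphi_i(x(t_i-t_1))\,d\mu+o(1).
\]
By induction on $k$, the finite-dimensional distributions of $x$ converge to those of $\mathbf x$. The paths are $1$-Lipschitz, so $x$ converges in law. Finally, \eqref{force} and the invariance of $\mu$ give $\mathbb E|\dot x(t+s)-\dot x(t)|\le Cs$, and the same bound holds for $\mathbf v$. Velocities are thus approximated by difference quotients uniformly in $\eps$, which proves the remaining assertion. \qed

\section{Proof of Theorem \ref{th2}}\label{proof2}

We first count scatterers along straight lines and use these counts to show that most trajectories are nondegenerate. A shadowing argument then gives regularity in the velocity for local averages of $F$. We transfer it to the position, and finally compare collisions with free flights. The observable $F$ is fixed throughout.

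\subsection{Step 0: Counting scatterers along a line}

We view $z=(x,v)$ as a ray. The \emph{abscissa} $s$ and the \emph{impact vector} $w\perp v$ of a scatterer $q$ on this ray are defined by $x+sv=q+\eps w$. The ray of a state $\zeta$ is $z^+(\zeta)$; in this way measures on states become measures on rays. Let
\[
\Sigma=\{\zeta:|w|<R\},\qquad\bar\nu=N^{-1}\nu|_\Sigma,\qquad\nu_r=\nu|_{\{|w|\le r\}}.
\]
Let $\tau(z)$ be the least positive abscissa of a scatterer with $|w|<R$, and let $Tz=(q,v,w)\in\Sigma$ be the corresponding state. We write $T\zeta=Tz^+(\zeta)$. The map $T$ follows straight lines and ignores the dynamics. For each $q$, $\nu$ is the Euclidean invariant measure on lines. Hence $T:\Sigma\to\Sigma$ is injective and preserves $\nu$ where it is defined.

Let $q\ne q'$ and $e=(q'-q)/|q'-q|$. Consider a line that passes $q$ and then $q'$ with impact vectors $|w|,|w'|\le M_2$. It meets the hyperplanes $q+e^\perp$ and $q'+e^\perp$ at points $q+\eps b$ and $q'+\eps b'$. Since $|q-q'|\ge c\ell$, the differences $v-e$, $w-b$ and $w'-b'$ are $O(\eps^{1/(2d)})$, and
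\begin{equation}\label{two}
d\nu=(1+o(1))\,\eps^{2d-2}|q-q'|^{1-d}\,db\,db'.
\end{equation}

\begin{lemma}\label{count}
Let $1/M_1\le h\le C$.
\begin{itemize}
\item[(i)] Let $I,I_0\subset[0,M_2]$ be intervals of length at least $1/M_2$. Count the scatterers with $|s|\le h$ and $|w|\in I$ on a ray, omitting $q$ for the ray of a state $(q,v,w)$. This count has integral at most $Ch\vol I$, both for $dz$ and for $(\vol I_0)^{-1}\nu|_{\{|w|\in I_0\}}$.
\item[(ii)] Let $1\le r\le M_1$, let $\fn=\fn(z;h,r)$ be the number of scatterers with $0<s<h$ and $|w|<r$, and let $K=h\vol[0,r]$. Then
\begin{equation}\label{var}
\int\Big|\frac{\fn}K-\frac1h\int_0^h\rho(x+sv)\,ds\Big|^2dz\le\frac CK.
\end{equation}
In particular, $|\{\fn=0\}|\le C/K$ and $\int(\fn-CK)_+^2\,dz\le CK$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $dz$, each scatterer contributes $Ch\eps^{d-1}\vol I$. For the other measure we use \eqref{two} and the bound $\eps^{d-1}\sum_{0<|q'-q|\le2h}|q-q'|^{1-d}\le Ch$, which follows from the separation of the points.

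(ii) We may discard the scatterers outside a large ball. Let $\mathsf k_v$ be the uniform probability density on the cylinder $\{0<y\cdot v<h,\ |P_vy|<\eps r\}$, so that $\fn/K=\int\mathsf k_v(y-x)\,dm_\eps(y)$. By \eqref{rho}, the same integral against $\rho$ differs from the line average in \eqref{var} by $O(\eps r/\ell)$. With $\sigma=m_\eps-\phi_\ell*\phi_\ell*m_\eps$, we must therefore bound
\[
\iint\Gamma(y-y')\,d\sigma(y)\,d\sigma(y'),\qquad\Gamma(y)=\int_{\Sp}\int_{\R^d}\mathsf k_v(x)\mathsf k_v(x+y)\,dx\,dv.
\]
The integral in $x$ equals $h^{-2}(h-|y\cdot v|)_+$ times a radial probability density in $P_vy\in\R^{d-1}$, supported in $|P_vy|\le2\eps r$. Integrating in $v$, we find
\[
\Gamma(0)\le\frac{C\eps^{1-d}}K,\qquad\Gamma(y)\le\frac{C}{h|y|^{d-1}},\qquad
\Gamma(y)=\frac{2(h-|y|)_+}{h^2|y|^{d-1}}+O\Big(\frac{\eps r}{h|y|^d}\Big)\quad(|y|\ge\ell).
\]
Expand the double integral as a sum over pairs $(q,q')$. The terms $\Gamma(0)$ contribute $C/K$. The other terms with $|q-q'|\le C\ell$ contribute $C\ell/h$. For the remaining pairs, $\Gamma$ varies by at most $C\ell h^{-1}|q-q'|^{-d}$ over the supports of the mollifiers, so these pairs contribute $C\ell L/h\le1/K$. This proves \eqref{var}, and the last two bounds follow from \eqref{rho}.
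\end{proof}

Let $h_0=(\log L)/N$ and $\Delta=R/\sqrt L$. A ray is \emph{clean} if $\tau\le h_0$ and if the scatterers with $-\eps R_*<s\le2h_0$ and $|w|\le2R_*$ have the following properties: there are at most $M_1$ of them, and each satisfies $s\ge1/M_1$ and $\big||w|-R\big|>2\Delta$. By Lemma \ref{angle},
\begin{equation}\label{tiny}
\Theta(r)\le\eps e^{-c\sqrt L}\qquad\text{for }r\ge R+\Delta.
\end{equation}

\begin{lemma}\label{clean}
For each of the measures $dz$, $\bar\nu$ and $\nu_r$ with $r$ fixed, the set $\{\tau>K/N\}$ has measure at most $C/K$ when $1\le K\le N$, and the rays that are not clean have measure $o(1)$.
\end{lemma}

\begin{proof}
For $dz$ the first claim follows from Lemma \ref{count}(ii). Next, the segments of length $K/N$ issued from the states in $\Sigma$ with $\tau>K/N$ are disjoint in phase space. They fill a volume $K\bar\nu(\tau>K/N)$, which is therefore bounded. Finally, suppose that $(q,v,w_0)$ has $|w_0|\le r$ and $\tau>K/N$. Then, for all $|w|<R/3$, the ray of $(q,v,w)$ has no scatterer with impact parameter below $R/3$ over the length $K/N$. The same volume argument, with $R/3$ in place of $R$, bounds the measure of these $(q,v)$ by $C/K$.

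By the first claim and Lemma \ref{count}(i), the rays that are not clean have measure at most $C/\log L+L^C/M_1+C(\log L)/\sqrt L$.
\end{proof}

\subsection{Step 1: Nondegenerate trajectories}

A collision is \emph{weak} if $\Theta<\eps/M_3$, \emph{strong} if $\Theta>\eps M_3$, and \emph{marginal} otherwise. By Lemma \ref{angle}, weak collisions have $|w|>R$. The marginal impact parameters, together with their $1/M_1$-neighborhood, lie in
\[
I_*=[(1-p)R,(1+p)R],\qquad p=C(\log L)^4/L.
\]
A collision rotates the line by the angle $\Theta$ about the scatterer. So in a bounded time, $CM_1$ weak collisions move the trajectory at most $\eps M_1^2/M_3$ away from its initial line.

Given an incoming state $\zeta_1$, let $\zeta_j=(q_j,v_j,w_j)$ be the incoming states of the successive collisions. Let $\tau_j$ be the difference of the abscissas of $q_{j+1}$ and $q_j$ on the ray of $S\zeta_j$. Let $n$ be the first index such that $\sum_{j<n}|q_{j+1}-q_j|\ge t_0+1$. Note that $n$ depends only on the sequence $(q_j)$. We call $\zeta_1$ \emph{good} if it is strong and if $\zeta_1,\dots,\zeta_n$ satisfy the following conditions.
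\begin{itemize}
\item[(G1)] $|w_j|\ge r_\eps$ and $1/M_1\le\tau_j\le1$. On the ray of $S\zeta_j$, no scatterer with $|s|\le2$ has $\big||w|-R_*\big|\le1/M_1$.
\item[(G2)] There is a strong collision between any two marginal ones.
\item[(G3)] Let $\zeta_m$ be marginal, and let $\zeta_i$ and $\zeta_k$ be the nearest strong collisions before and after it. Set $s_-=\tau_i+\dots+\tau_{m-1}$ and $s_+=\tau_m+\dots+\tau_{k-1}$, with $s_+=\infty$ if there is no such $k\le n$. Then
\[
\big|\eps^{-1}\Theta'(|w_m|)+1/s_-+1/s_+\big|\ge1/M_2.
\]
\end{itemize}
Condition (G1) implies $n\le CM_1$. Condition (G3) says that $q_m$, acting as a lens, does not focus $q_i$ onto $q_k$.

\begin{lemma}\label{goodlem}
The states that are not good have $\bar\nu$-measure $o(1)$.
\end{lemma}

\begin{proof}
We first show that the trajectories on which one of (G1)--(G3) is violated before time $t_0+4$ have $\mu$-measure $o(1)$. It is enough to show that the collisions at which a violation occurs have $\nu$-measure $o(1)$.

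\emph{Condition (G1).} A flight with $\tau_j>1$ contains a segment of length $1/4$ made of rays with $\tau>1/2$. By Lemma \ref{clean}, such flights have $\nu$-measure at most $C/N$. By Lemma \ref{count}(i), the other violations have measure at most $Cr_\eps^{d-1}+L^C/M_1$. From now on we consider trajectories that satisfy (G1).

\emph{Condition (G2).} Suppose that marginal collisions at $q$ and $q'$ are separated only by weak ones. Then the outgoing line at $q$ has impact parameters in $I_*$ at both $q$ and $q'$, and impact parameters above $R/2$ at all scatterers in between. Call the pair $(q,q')$ \emph{exposed} if it admits such a line. By Lemma \ref{count}(i), the pairs with $|q-q'|\le1/N$ contribute at most $CNp^2$.

Now let $(q,q')$ be exposed with $h\le|q-q'|<2h$ and $h\ge1/N$, and fix such a line. Consider the rays that start within $\eps R/10$ of the line, between $h/4$ and $h/2$ past $q$, with a direction within $\eps R/(20h)$ of that of the line. They form a set of measure at least $ch^{2-d}(\eps R)^{2d-2}$. Each of them belongs to $W=\{\fn(\cdot\,;h/4,R/4)=0\}$, and for each of them both $q$ and $q'$ are counted in $\tilde\fn(x,v)=\fn((x-2hv,v);4h,2R)$. By Lemma \ref{count}(ii),
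\[
\int_W\tilde\fn^2\,dz\le C(Nh)^2|W|+2\int(\tilde\fn-CNh)_+^2\,dz\le CNh.
\]
There are thus at most $CNh^{d-1}(\eps R)^{2-2d}$ such pairs. By \eqref{two}, each contributes at most $Cp^2(\eps R)^{2d-2}h^{1-d}$. Summing over dyadic $h$, we obtain the total
\[
CNp^2\log L=CL^{\frac{d-1}a-2}(\log L)^9,
\]
which tends to zero because $a>(d-1)/2$.

\emph{Condition (G3).} Assume (G2) as well. Since $c\le1/s_-+1/s_+\le2M_1$, a violation forces $\eps L^{-C}\le\Theta(|w_m|)\le\eps M_1^2$. Then $q_i$ and $q_k$ lie within $\eps M_1^3$ of the line $q_m+\R v_m$. Moreover, $-\eps^{-1}\Theta'(|w_m|)$ is within $2/M_2$ of one of the numbers
\[
|q_m-q_i|^{-1},\qquad|q_m-q_i|^{-1}+|q_m-q_k|^{-1}.
\]
By Lemma \ref{count}(i), outside a set of $(q_m,v_m)$ of measure $CM_1^{-3}$, there are at most $M_1^{3d}$ scatterers that close to the line and at bounded distance from $q_m$. They give at most $M_1^{7d}$ possible numbers, which do not depend on $w_m$. By the lower bound on $\Theta''$, each number confines $|w_m|$ to a set of length $L^C/M_2$. The violations therefore have $\nu$-measure at most $L^C(M_1^{-3}+M_1^{7d}/M_2)=o(1)$.

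It remains to pass from $\mu$ to $\bar\nu$. The states that are not strong have $\bar\nu$-measure $O(p)$. Fix $\lambda\in(0,1)$. By Lemmas \ref{count} and \ref{clean}, outside a set of $\bar\nu$-measure $C\lambda+o(1)$, the ray of the reversed state $(q,-v,w)$ is clean and has $\tau>2\lambda/N$. By \eqref{tiny}, the trajectory then has no collision in $\Sigma$ during the time $\lambda/N$ that precedes $\zeta=(q,v,w)$. These pieces of trajectory are therefore disjoint, and those attached to a set $B$ of states have $\mu$-measure $\lambda\bar\nu(B)$. If $\zeta$ is strong but not good, its piece lies in the exceptional set of the first part of the proof. So the states that are not good have $\bar\nu$-measure at most $C\lambda+o(1)$, and $\lambda$ is arbitrary.
\end{proof}

\subsection{Step 2: Shadowing and regularity in $v$}

Let $\zeta_1$ be good, and write $r_j=|w_j|$ and $\Theta_j=\Theta(r_j)$. A line near the state $(q,v,w)$ has coordinates $(\alpha,\beta)\in v^\perp\times v^\perp$ if it passes through $q+\eps(w+\beta)$ in the direction of $v+\alpha$. We use these coordinates at $\zeta_j$ and $S\zeta_j$, and identify $v_j^\perp$ with $v_{j+1}^\perp$ by the rotation in the plane of the collision. The $j$-th flight is then the map $(\alpha,\beta)\mapsto(\alpha,\beta+\tau_j\alpha/\eps)$. The $j$-th collision is a map $S_j=(S_j^1,S_j^2)$ that fixes the origin. By \eqref{S} and Lemma \ref{angle}(i), on the ball of radius $1/M_1$,
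\begin{equation}\label{Sj}
\|S_j-\mathrm{id}\|_{C^2}\le L^C(\Theta_j+\eps^2),\qquad
S_j'(0)=\begin{pmatrix}\mathsf C_j&\eps\Lambda_j\\-\mathsf P_j&\mathsf C_j\end{pmatrix}.
\end{equation}
In the splitting of $v_j^\perp$ into $\R w_j$ and its orthogonal complement, the blocks are
\[
\mathsf C_j=\operatorname{diag}(1,\cos\Theta_j),\quad\eps\Lambda_j=\operatorname{diag}\big(\Theta'(r_j),r_j^{-1}\sin\Theta_j\big),\quad\mathsf P_j=\operatorname{diag}(0,r_j\sin\Theta_j).
\]

Write the slopes as $\eps y_j$, and let $\lambda_j=\max(1,\Theta_j/\eps)$. For $\xi=(\beta_1,y_2,\beta_2,\dots,y_n,\beta_n)$, let $E(\xi)$ be the vector with components
\begin{equation}\label{E}
\begin{aligned}
&\lambda_j^{-1}\big(y_{j+1}-\eps^{-1}S_j^1(\eps y_j,\beta_j)\big),&&1\le j\le n,\\
&\beta_{j+1}-S_j^2(\eps y_j,\beta_j)-\tau_jy_{j+1},&&1\le j<n,
\end{aligned}
\end{equation}
where $y_1=y_{n+1}=0$. The equation $E=0$ describes a nearby trajectory with prescribed first and last directions. We use the maximum norm over the components.

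\begin{lemma}\label{linear}
The matrix $E'(0)$ is invertible, and $\|E'(0)^{-1}\|\le M_3^2$.
\end{lemma}

\begin{proof}
Fix $\xi$, and let $\mathsf e=M_3|E'(0)\xi|+|\xi|/M_3$. We write $\simeq$ for equality up to $M_1^C\mathsf e$.

At a strong collision, $\|\Lambda_j^{-1}\|\le L^C/\lambda_j$ by Lemma \ref{angle}(ii), and $\lambda_j\ge M_3$. The first line of \eqref{E} then gives $\beta_j\simeq0$. At the other collisions $\|\mathsf C_j-I\|\le\eps$ and $\lambda_j\le M_3$, so that $y_{j+1}\simeq y_j+\Lambda_j\beta_j$. At a weak collision $\|\Lambda_j\|\le L^C/M_3$, and this reduces to $y_{j+1}\simeq y_j$. In all cases the second line gives $\beta_{j+1}\simeq\beta_j+\tau_jy_{j+1}$.

Consider two consecutive strong collisions $i<k$. If all collisions between them are weak, then $(\tau_i+\dots+\tau_{k-1})y_{i+1}\simeq0$. Otherwise there is exactly one marginal collision $m$ between them, and
\[
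y_m\simeq\beta_m/s_-,\qquad y_{m+1}\simeq-\beta_m/s_+,\qquad(\Lambda_m+1/s_-+1/s_+)\beta_m\simeq0.
\]
The eigenvalue of the last matrix along $w_m$ is controlled by (G3), and the other one is at least $1/s_-$. In both cases, all components of $\xi$ between $i$ and $k$ are bounded by $M_1^CM_2\mathsf e$. After the last strong collision the argument is the same, with the condition $y_{n+1}=0$ and $s_+=\infty$. Hence $|\xi|\le M_1^CM_2\mathsf e$, and the lemma follows since $M_1^CM_2/M_3\to0$.
\end{proof}

Let $\delta=\delta(\eps)$, to be chosen in Step 3, satisfy
\begin{equation}\label{delta}
\exp\big(-(\log L)^5\big)\le\delta\le M_3^{-10}.
\end{equation}
Let $G(x,v)$ be the average of $F(x+\eps\eta,v)$ over $\eta\perp v$, $|\eta|\le\delta$. We set $g=G\circ z^-$ and $g^+=G\circ z^+$. For $\zeta=(q,v,w)$ we define the neighborhood
\[
\cN(\zeta)=\big\{(q,\tilde v,\tilde w):\ |\tilde v-v|\le\delta^2\Theta(|w|)+\eps/\delta,\ \ |\tilde w-w|\le\delta^2\big\}.
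\]

\begin{proposition}\label{reg}
There is a function $\omega:\Sigma\to[0,2]$ with $\int\omega\,d\bar\nu\to0$ such that, for every $\zeta\in\Sigma$:
\begin{itemize}
\item[(i)] $|g(\tilde\zeta)-g(\zeta)|\le\omega(\zeta)$ for all $\tilde\zeta\in\cN(\zeta)$;
\item[(ii)] $|G(z)-g(\zeta)|\le\omega(\zeta)$ for every clean ray $z$ with $Tz\in\cN(\zeta)$.
\end{itemize}
\end{proposition}

\begin{proof}
We set $\omega=2$ where $|w|<1$ or $\Theta(|w|)<\eps\delta^{-3}$. This set has $\bar\nu$-measure $o(1)$ by Lemma \ref{angle}(iii). For any other $\zeta=(q,v,w)$, the disc $B=B(w,\delta)\subset v^\perp$ lies in $\{|b|<R\}$. Let $\omega_0(\zeta)$ be the proportion of $b\in B$ for which $(q,v,b)$ is not good. By Lemma \ref{goodlem} and Fubini's theorem, $\int\omega_0\,d\bar\nu\to0$.

A \emph{front} is a map $\alpha:B(w,3\delta)\to v^\perp$ with $\|\alpha\|_{C^1}\le C\delta^2\Theta(|w|)$. It defines the family of lines through $q+\eps b$ in the direction of $v+\alpha(b)$. Let $F_\alpha(b)$ be the value of $F\circ z^-$ on such a line, so that $g(\zeta)$ is the average of $F_0$ over $B$. We claim that, uniformly in $\zeta$ and $\alpha$,
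\begin{equation}\label{front}
\Big|\frac1{|B|}\int_BF_\alpha(b)\,db-g(\zeta)\Big|\le C\omega_0(\zeta)+o(1).
\end{equation}

\emph{Shadowing.} Let $b\in B$ be such that $\zeta_1=(q,v,b)$ is good. Define $E_\alpha$ by \eqref{E}, but with $\eps y_1=\alpha(b+\beta_1)$. Since $\eps\lambda_1=\Theta_1$ is comparable to $\Theta(|w|)$, \eqref{Sj} gives
\begin{equation}\label{pert}
|E_\alpha(0)|\le L^C\delta^2,\qquad\|E_\alpha'(\xi)-E'(0)\|\le L^C\delta\quad\text{for }|\xi|\le\delta.
\end{equation}
By Lemma \ref{linear}, $\xi\mapsto\xi-E'(0)^{-1}E_\alpha(\xi)$ is a contraction of the ball $|\xi|\le\delta$. So $E_\alpha$ has a unique zero $\xi$ in this ball, and $|\xi|\le M_3^3\delta^2$. By the margins in (G1), $\xi$ describes a true trajectory whose first $n$ collisions are with $q_1,\dots,q_n$. It starts on the front at $\Pi(b)=b+\beta_1$ and leaves $q_n$ in the same direction as the trajectory of $\zeta_1$. The two paths stay within $Cn\eps R_*$ of each other up to time $t_0$. Hence
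\begin{equation}\label{same}
F_\alpha(\Pi(b))=F_0(b)+o(1),\qquad|\Pi(b)-b|\le M_3^3\delta^2=o(\delta).
\end{equation}

\emph{The map $\Pi$ is injective.} Suppose that $\Pi(b)=\Pi(b^*)$. The two sequences of scatterers are initial segments of the same sequence, so they coincide by the definition of $n$. The last directions coincide as well. The trajectory of $b^*$ is then a zero of the map $E$ attached to $b$, of norm at most $L^CM_3^3\delta^2\le\delta$. By uniqueness, $b^*=b$.

\emph{The Jacobian of $\Pi$ is $1+o(1)$.} Let $Y_\alpha$ be the slope $y_{n+1}$ after the $n$-th collision, as a function of the starting point on the front. All components of \eqref{E} except the one containing $y_{n+1}$ form a triangular system in $(y_2,\beta_2,\dots,y_n,\beta_n)$, with diagonal blocks $\lambda_j^{-1}I$ and $I$. Eliminating these variables, we find at the zero $\xi$
\[
|\det E_\alpha'(\xi)|=|\det Y_\alpha'(\Pi(b))|\prod_{j\le n}\lambda_j^{1-d},
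\]
and likewise for $\alpha=0$. By \eqref{pert} and Lemma \ref{linear},
\[
\frac{|\det Y_\alpha'(\Pi(b))|}{|\det Y_0'(b)|}=\big|\det\big(E'(0)^{-1}E_\alpha'(\xi)\big)\big|=1+O(nM_3^3\delta)=1+o(1).
\]
Good points close to $b$ have the same sequence of scatterers as $b$. By uniqueness, $\Pi$ agrees at these points with the local diffeomorphism $Y_\alpha^{-1}\circ Y_0$, which proves the assertion.

Thus $\Pi$ maps the good part of $B$ onto a set whose symmetric difference with $B$ has measure at most $(\omega_0(\zeta)+o(1))|B|$. Changing variables and using \eqref{same}, we obtain \eqref{front}.

\emph{Conclusion.} In case (i), $g(\tilde\zeta)$ is an average over the states $(q,\tilde v,\tilde w+\eta)$, $|\eta|\le\delta$. In case (ii), write $z=(x,\tilde v)$ and $Tz=(q,\tilde v,\tilde w)$, and follow the trajectories issued from $(x+\eps\eta,\tilde v)$, $|\eta|\le4\delta$. Before reaching $q$ they have at most $M_1$ collisions, all with $|w|\ge R+\Delta$. In the coordinates $(y,\beta)$ relative to the line of $z$, each of these collisions is within $e^{-c\sqrt L}$ of the identity in $C^1$, by \eqref{tiny} and Lemma \ref{angle}(i). The flights are shears of total length at most $2h_0$. So the trajectories arrive at $q$ with directions $\tilde v+O(\eps)$ and impact vectors $\tilde w+\eta+O(\delta^2)$, where the errors are measured in $C^1$ with respect to $\eta$. On the way, $F$ changes by $O(h_0)$.

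In both cases the lines with $|\eta|\le4\delta$ contain a front, because $\eps/\delta\le\delta^2\Theta(|w|)$. They cross $q+v^\perp$ at $q+\eps b$, with $b=w+P_v\eta+O(L^C\delta^2)$ in $C^1$. The average over $|\eta|\le\delta$ therefore differs by $o(1)$ from the average in \eqref{front}. We may take $\omega=\min(2,C\omega_0+o(1))$.
\end{proof}

\subsection{Step 3: Regularity in $x$}

For uniformly bounded functions on $\Sigma$, we write $\varphi\approx\varphi'$ if $\int|\varphi-\varphi'|\,d\bar\nu\to0$. We set $g\circ T=0$ where $T$ is not defined.

\begin{proposition}\label{inv}
There is a choice of $\delta$ satisfying \eqref{delta} for which $g\circ T\approx g$.
\end{proposition}

\begin{proof}
\emph{Choice of $\delta$.} The number of scales $\delta_k=M_3^{-10\cdot3^k}$ that satisfy \eqref{delta} tends to infinity. Let $\mathsf m$ be the Fourier multiplier of the average over the unit ball of $\R^{d-1}$. Since $|1-\mathsf m(\xi)|\le|\xi|$ and $|\mathsf m(\xi)|\le C/|\xi|$, the sum $\sum_k|\mathsf m(\delta_k\xi)-\mathsf m(\delta_{k+1}\xi)|^2$ is bounded. We apply Plancherel's theorem in $w$ to $(F\circ z^\pm)1_{|w|<2R}$. It yields a scale $\delta=\delta_k$ such that both $g$ and $g^+$ change by $o(1)$ in $L^2(\bar\nu)$ when $\delta$ is replaced by $\delta^3$.

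\emph{Crossing a collision.} Let $\langle\cdot,\cdot\rangle$ be the product in $L^2(\bar\nu)$. Let $\varphi$ be bounded, and suppose that its oscillation in $w$ over balls of radius $\delta^3$ is $\approx0$. By the choice of $\delta$,
\[
\langle F\circ z^-,\varphi\rangle=\langle g,\varphi\rangle+o(1),\qquad\langle F\circ z^+,\varphi\rangle=\langle g^+,\varphi\rangle+o(1).
\]
This applies to $\varphi=g$ by Proposition \ref{reg}(i). It also applies to $\varphi=g\circ S^{-1}$, since Lemma \ref{angle}(i) gives $S^{-1}(q,v,w+\eta)\in\cN(S^{-1}(q,v,w))$ for $|w|\ge1$ and $|\eta|\le\delta^3$. Using \eqref{lip} and the invariance of $\bar\nu$ under $S$, we get
\[
\langle g^+,g\circ S^{-1}\rangle=\langle F\circ z^+\circ S,g\rangle+o(1)=\langle F\circ z^-,g\rangle+o(1)=\|g\|^2+o(1).
\]
On the other hand, $g^+\approx g\circ T$ by Proposition \ref{reg}(ii) and Lemma \ref{clean}, so $\|g^+\|\le\|g\|+o(1)$. Expanding $\|g^+-g\circ S^{-1}\|^2$, we conclude that
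\begin{equation}\label{ST}
g\circ S^{-1}\approx g^+\approx g\circ T.
\end{equation}

\emph{Tilting a line.} Let $J(q,v,w)=(q,v,(1-L^{-1/2})w)$. We claim that $g\circ J\approx g$. Let $\zeta=(q,v,w)$ have $1<|w|<R-1$ and a clean ray. Let $q'$ be the scatterer of $T\zeta$, and let $(b,b')$ be the coordinates of the line as in \eqref{two}. Define $\hat\zeta$ as the state at $q$ of the line with coordinates $(b,(1-L^{-1/2})b')$.

Between $q$ and $q'$ the line has moved by at most $(1+o(1))\eps\Delta$. Since the ray of $\zeta$ is clean, $T\hat\zeta$ is again a state at $q'$. Consequently $\zeta\mapsto\hat\zeta$ is injective, and its Jacobian is $1+o(1)$ by \eqref{two}. Since $|q-q'|\ge1/M_1$, the state $\hat\zeta$ is within $\eps M_1^2$ of $\zeta$, and $T\hat\zeta$ is within $\eps M_1^2$ of $JT\zeta$. So $S^{-1}\hat\zeta\in\cN(S^{-1}\zeta)$ and $T\hat\zeta\in\cN(JT\zeta)$. Proposition \ref{reg}(i) and \eqref{ST} now give, as functions of $\zeta$,
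\[
g(JT\zeta)\approx g(T\hat\zeta)\approx g(S^{-1}\hat\zeta)\approx g(S^{-1}\zeta)\approx g(T\zeta).
\]
By Lemma \ref{clean}, applied to rays and to reversed rays, the states $T\zeta$ cover $\Sigma$ up to $\bar\nu$-measure $o(1)$. This proves the claim.

\emph{Removing the deflection.} Outside a set of $\bar\nu$-measure $o(1)$ we have $|w|^a\ge L^{3/4}$. There, Lemma \ref{angle}(iii) and \eqref{delta} give
\[
\Theta(|w|)\le\delta^2\,\Theta\big((1-L^{-1/2})|w|\big),\qquad R\,\Theta(|w|)\le\delta^2.
\]
Hence $JS^{-1}\zeta\in\cN(J\zeta)$, and $g\circ J\circ S^{-1}\approx g\circ J$ by Proposition \ref{reg}(i). Altogether,
\[
g\circ T\approx g\circ S^{-1}\approx g\circ J\circ S^{-1}\approx g\circ J\approx g.\qedhere
\]
\end{proof}

\subsection{Step 4: Conclusion}

We fix $\delta$ as in Proposition \ref{inv}. The theorem follows from the three identities
\begin{align}
\int\Psi\,(F\circ z^+)\,d\nu&=\int\psi g\,d\bar\nu+o(1),\label{c1}\\
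\int\psi g\,d\bar\nu&=\int\psi\rho F\,dz+o(1),\label{c2}\\
\int\psi\rho F\,dz&=\int\psi F\,dz+o(1).\label{c3}
\end{align}

\paragraph{Proof of \eqref{c1}.} Let $\Psi$ be supported in $\{|w|\le r\}$. By the uniform continuity of $\Psi$, we may replace $F\circ z^+$ by $g^+$. Let $\bar g(q,v)$ be the average of $g(q,v,\cdot)$ over $|w|<R$. Since $\int\Psi\bar g\,d\nu=\int\psi g\,d\bar\nu$, it is enough to show that
\begin{equation}\label{hard}
\int|g^+-\bar g|\,d\nu_r\longrightarrow0.
\end{equation}

Fix $K$. Call a pair $(q,q')$ \emph{regular} if $1/M_1\le|q-q'|\le1$ and at most $K^2$ scatterers lie within $2\eps R$ of the segment $[q,q']$. For such a pair and $|b|,|b'|<R$, let $\zeta$ and $\zeta'$ be the states at $q$ and $q'$ of the line $(b,b')$, and set
\[
\mathcal E(q,q',b,b')=|g(\zeta')-g(\zeta)|+\omega(\zeta)+\omega(\zeta').
\]
We have $\zeta'=T^j\zeta$ for some $j\le K^2$, and $(\zeta,j)$ determines the pair. Propositions \ref{reg} and \ref{inv}, together with \eqref{two}, therefore give
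\begin{equation}\label{pairs}
\sum_{(q,q')\text{ regular}}\frac{\eps^{2d-2}}{|q-q'|^{d-1}}\;\frac1N\iint\mathcal E\,db\,db'\longrightarrow0.
\end{equation}

By Lemmas \ref{count}(i) and \ref{clean}, outside a set of $\nu_r$-measure $C/K+o(1)$, a state $\zeta_0=(q,v_0,w_0)$ has a clean ray with $\tau\le K/N$, and the scatterer $q'$ of $T\zeta_0$ forms a regular pair with $q$. Let $(b_0,b')$ be the coordinates of its line, so that $|b_0|\le r+1$ and $|b'|<R$. Let $O$ be the smallest rotation that takes the direction of $q'-q$ to $v_0$. For every $|b|<R$, the direction of the line $(b,b')$ is within $\eps M_1^2$ of $v_0$. Its states $\zeta,\zeta'$ thus satisfy $T\zeta_0\in\cN(\zeta')$ and $(q,v_0,Ob)\in\cN(\zeta)$. By Proposition \ref{reg},
\[
|g^+(\zeta_0)-g(q,v_0,Ob)|\le\mathcal E(q,q',b,b').
\]
We average over $|b|<R$, integrate in $(b_0,b')$ by means of \eqref{two}, and sum over the regular pairs. By \eqref{pairs}, the integral in \eqref{hard} is at most $C/K+o(1)$. As $K$ is arbitrary, \eqref{hard} follows.

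\paragraph{Proof of \eqref{c2}.} Let $\hat G(z)=g(Tz)$. Fix $K$ and let $h=K/N$. The change of variables $x=q+\eps w-sv$ gives
\begin{equation}\label{smear}
\int\psi\hat G\,\frac{\fn(z;h,R)}K\,dz=\int\frac1h\int_0^h(\psi\hat G)(q+\eps w-sv,v)\,ds\,d\bar\nu(\zeta).
\end{equation}
On the right, $\hat G$ equals $g(T^{-j}\zeta)$, where $j$ is at most the number of scatterers with $|w|<R$ on the length $h$ behind $\zeta$. This number has $\bar\nu$-integral at most $CK$. By Proposition \ref{inv}, the right side of \eqref{smear} is $\int\psi g\,d\bar\nu+o(1)$.

On the left, \eqref{var} allows us to replace $\fn/K$ by $h^{-1}\int_0^h\rho(x+sv)\,ds$, with an error $CK^{-1/2}$. Along a straight line, $\hat G$ is piecewise constant and jumps by $g(T\zeta)-g(\zeta)$ at each $\zeta\in\Sigma$. For $0\le s\le h$ we thus have
\[
\int|\hat G(x-sv,v)-\hat G(x,v)|\,dz\le K\int|g\circ T-g|\,d\bar\nu\longrightarrow0.
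\]
So the left side of \eqref{smear} is $\int\psi\rho\hat G\,dz+O(K^{-1/2})+o(1)$. Next, Proposition \ref{reg}(ii) and Lemma \ref{clean} give
\[
\int|G-\hat G|\,dz\le K\int\omega\,d\bar\nu+\frac CK+o(1).
\]
Finally, $\int\psi\rho G\,dz=\int\psi\rho F\,dz+o(1)$, because $\psi\rho$ changes by $o(1)$ under translations of size $\eps\delta$. Letting $\eps\to0$ and then $K\to\infty$, we obtain \eqref{c2}.

\paragraph{Proof of \eqref{c3}.} We use the averaging lemma of DiPerna and Lions \cite{DL} in its stationary form. If $f,f_0,f_1$ are bounded in $L^2(\R^d_x\times\R^d_v)$ and $v\cdot\nabla_xf=f_0+\operatorname{div}_vf_1$, then $\int f\varphi(v)\,dv$ is bounded in $H^{1/4}(\R^d)$ for each $\varphi\in C_c^\infty$. The same holds for $v\in\Sp$ and $f_1$ tangent to the sphere, as one sees by extending $f$ homogeneously and multiplying by a radial cutoff.

By \eqref{lip} and the invariance of $\mu$, we have $|\int F\,\cX\varphi\,d\mu|\le C\|\varphi\|_{L^1}$ for all test functions $\varphi$. This means that the distribution
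\[
v\cdot\nabla_x(\kappa^{d-1}F)+\operatorname{div}_v(\kappa^{d-2}FP_v\nabla\kappa)
\]
is a uniformly bounded function. By \eqref{force}, $\phi_\ell*|\nabla\kappa|\le C$. Hence $f_\ell=\phi_\ell*(\kappa^{d-1}F)$ satisfies the hypotheses of the averaging lemma and has a fixed compact support. Its velocity averages are therefore relatively compact in $L^2(\R^d)$.

By density we may assume that $\psi=\psi_1(x)\psi_2(v)$ with smooth factors. Since $\rho-1=\phi_\ell*(\rho_0-1)$ and $\kappa\to1$ in measure,
\[
\int\psi(\rho-1)F\,dz=\int(\rho_0-1)\,\psi_1\Big(\int f_\ell\psi_2\,dv\Big)dx+o(1).
\]
The right side tends to zero by \eqref{rho} and compactness. This proves \eqref{c3}, and with it Theorem \ref{th2}. \qed

\end{document}
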